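\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rep}[1]{\langle #1\rangle}
\newcommand{\val}{\operatorname{val}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Carry propagation and the digits of prime numbers\\ in a rational base}
\author{Claude}
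\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the numeration system with rational base~$p/q$, the representations of the
integers form a language which is not even context-free when $q>1$, and little
is known about the statistics of their digits. We show that the limited
propagation of carries is enough to determine these statistics, on the
integers and on the prime numbers.

We solve Gelfond's problem on primes in every rational base: apart from one
obvious congruence, the sum of digits of primes is equidistributed in residue
classes, with a power saving in the error term. We also prove a prime number
theorem for every sequence that a finite automaton computes from the
representations in base~$p/q$, and we show that all such sequences have
logarithmic frequencies, on the integers and on the primes.

The proof has a combinatorial, an algebraic and an analytic part. It relies on
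the joint distribution of only two blocks of digits at a time.
\end{abstract}

\section{Introduction}

When $1$ is added to an integer, a carry runs through its last digits and then,
most of the time, quickly dies. Berth\'e, Frougny, Rigo and
Sakarovitch~\cite{BFRS} have measured the mean length of this run in many
numeration systems. Among these, the \emph{rational base numeration systems}
of~\cite{AFS} stand apart. The mean length is $p/(p-q)$ in base~$p/q$, but
neither the algebraic nor the ergodic method of~\cite{BFRS} applies to them. The
language of representations satisfies no iteration lemma, and its infinite
branches are tied to Mahler's problem on the powers of~$3/2$.

The carry propagation involves the last few digits only. We are interested here
in functions of \emph{all} the digits, the prototype of which is their
sum~$s(n)$. The standard test of our understanding of a numeration system is the
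one proposed by Gelfond~\cite{Gel}: find the distribution of~$s(n)$ in residue
classes when $n$ runs through an arithmetic progression, and when it runs
through the primes.

In an integer base, Gelfond settled the first question, and Mauduit and
Rivat~\cite{MR} the second. M\"ullner~\cite{Mul} proved a prime number theorem
for automatic sequences, and Adamczewski, Drmota and M\"ullner~\cite{ADM}
established the existence of their logarithmic frequencies along the primes.
Drmota, M\"ullner and Spiegelhofer~\cite{DMS} treated the sum of digits of
primes in the Fibonacci system. In all these cases the language of
representations is accepted by a finite automaton.

Much less is known in a rational base. Morgenbesser, Steiner and
Thuswaldner~\cite{MST} obtained the mean number of occurrences of a pattern, and
hence the mean value of~$s(n)$. The parity of~$s(n)$ in base~$3/2$ was studied by
Dekking~\cite{Dek}, and it was only recently that Cassaigne, Espinoza, Rigo and
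Stipulanti~\cite{CERS} proved that both parities have frequency~$1/2$ on the
integers. We know of no earlier result of this kind on the primes. One obstacle
is easy to describe. An integer of size~$X$ has about $\log X/\log(p/q)$ digits,
and it is already determined by the last $\log X/\log p$ of them. The digits are
thus very far from independent.

\medskip
Throughout, $p>q\ge1$ are coprime, $A=\{0,\dots,p-1\}$, $\Lambda$ is the von
Mangoldt function, and $e(t)=\exp(2\pi i t)$. For $f\colon A\to\R/\Z$ with
$f(0)=0$, let $s_f(n)$ be the sum of the values of~$f$ on the digits of~$n$ in
base~$p/q$. There is one obstruction to equidistribution, which generalizes
casting out nines: $s(n)\equiv qn \pmod{p-q}$. We show that there is no other.

\begin{theorem}\label{t.digit}
Suppose that $f$ is not of the form $f(a)=\beta a$ with $(p-q)\beta\in\Z$. There
exists $\delta>0$ such that, uniformly in $\theta\in\R$,
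\[
\sum_{n\le X}e\bigl(s_f(n)+\theta n\bigr)\ll X^{1-\delta}
\qquad\text{and}\qquad
\sum_{n\le X}\Lambda(n)\,e\bigl(s_f(n)+\theta n\bigr)\ll X^{1-\delta}.
\]
\end{theorem}

\begin{corollary}\label{c.gelfond}
Let $m\ge1$ and $d=\gcd(m,p-q)$. There exists $\delta>0$ such that, for
every~$b$, with $\varpi$ running through the primes,
\[
\#\{\varpi\le X\mid s(\varpi)\equiv b \bmod m\}
=\frac dm\,\#\{\varpi\le X\mid q\varpi\equiv b\bmod d\}+O(X^{1-\delta}).
\]
For every irrational~$\alpha$, the numbers $\alpha s(\varpi)$ are equidistributed
modulo~$1$.
\end{corollary}

In base~$3/2$, for instance, the sum of digits of primes is equidistributed
modulo every integer. Our second theorem deals with all
\emph{$p/q$-automatic sequences}~\cite{RS}, that is, the sequences whose $n$-th
term is the output of a finite automaton fed with the representation of~$n$. It
says that no automaton can tell the primes from the integers coprime to a
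suitable modulus.

\begin{theorem}\label{t.auto}
Let $x\colon\N\to\C$ be $p/q$-automatic. There exists $Q\ge1$ such that
\[
\sum_{n\le X}\Lambda(n)\,x(n)=
\frac{Q}{\varphi(Q)}\sum_{\substack{n\le X\\ \gcd(n,Q)=1}}x(n)+o(X).
\]
Moreover, the two following limits exist:
\[
\lim_{X\to\infty}\frac1{\log X}\sum_{1\le n\le X}\frac{x(n)}{n},
\qquad
\lim_{X\to\infty}\frac1{\log X}\sum_{1\le n\le X}\frac{\Lambda(n)\,x(n)}{n}.
\]
\end{theorem}

The logarithmic weights are needed, as the parity of the length of the
representation shows. For $q=1$ these statements are known from the works quoted
above, and we merely give another proof.

\medskip
We cut the representation into blocks and remove all of them but one by means of
the Cauchy--Schwarz inequality. What remains is a Gowers norm. This strategy is
due to Spiegelhofer~\cite{Spi} and is central in~\cite{DMS}. Gowers norms of
automatic sequences in an integer base were estimated by Konieczny~\cite{Kon}
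and by Byszewski, Konieczny and M\"ullner~\cite{BKM}, from whom we take the idea
of attaching a group of cubes to an automaton. What makes a rational base
accessible is that we give each block its own independent shift, and treat all
shifts in one inequality. We then need only an upper bound for the number of
integers with \emph{two} prescribed blocks. That bound can be read off the tree
of representations, and the divisor bound transfers it to products. No Fourier
expansion of the digits is used.

The paper is organized as follows. Section~\ref{s.prelim} sets up the notation.
Section~\ref{s.comb} contains the two counting lemmas, the first of which is a
form of the carry propagation estimate. In Section~\ref{s.alg}, we split what an
automaton computes into a periodic part and a part with small Gowers norms.
Section~\ref{s.ana} bounds the sums of the latter over products and over primes.
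The two theorems are derived in Section~\ref{s.end}.

\section{Preliminary notions}\label{s.prelim}

\subsection{Rational base numeration systems}

We write $B=p/q$ and $\kappa=\log p/\log B\ge1$. For $n\in\Z$, let
\[
P(n)=\lfloor qn/p\rfloor
\qquad\text{and}\qquad
a_i(n)=qP^i(n)-pP^{i+1}(n)\in A .
\]
For $n\ge0$, the \emph{representation} $\rep n$ is the word $\cdots a_1(n)a_0(n)$
without its leading zeroes, and $P(n)$ is the parent of~$n$ in the tree of
representations. The \emph{value} of a word $w=w_{L-1}\cdots w_0$ is
$\val(w)=\sum w_iB^i$. It lies in the ring $\Z[B]=\Z[1/q]$, where congruences
between values are understood.\begin{example}
In base $3/2$, the primes $2,3,5,7,11$ are written $21$, $210$, $2101$, $2122$,
$21221$.
\end{example}

By induction on~$j$,
\begin{equation}\label{q.split}
qn=\val\bigl(a_{j-1}(n)\cdots a_0(n)\bigr)+qP^j(n)B^j .
\end{equation}
Hence $\val\rep n=qn$ and, uniformly in $j$ and~$n$,
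\begin{equation}\label{q.linear}
P^j(n)=B^{-j}n+O(1).
\end{equation}
The map $P^j$ is non-decreasing and onto. By~\eqref{q.linear}, its fibers are
intervals of $O(B^j)$ integers, and it is additive up to a bounded error.

Since $P(n+pt)=P(n)+qt$, the last $\lambda$ digits of~$n$ and the residue of~$n$
modulo~$p^\lambda$ determine each other. The block of digits in positions
$[j,j+\lambda)$ can therefore be identified with
\[
W_{j,\lambda}(n)=P^j(n)\bmod p^\lambda .
\]
In particular, $P^\rho(n)\bmod p^\lambda$ depends only on
$n\bmod p^{\lambda+\rho}$.

Words of the same length are added from right to left. Starting from $c_0=0$,
the digit $x_i\in A$ and the carry~$c_{i+1}$ are given by
\begin{equation}\label{q.add}
(\text{sum of the digits in column }i)+qc_i=x_i+pc_{i+1}.
\end{equation}
If the last carry is zero, the resulting word has the sum of the values as its
value. If the last carry is discarded, the algorithm performs addition
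modulo~$p^L$, where $L$ is the length. When $k+1$ words are added, the carries
are at most $(k+1)p$, and a nonzero carry strictly decreases at a column of
zeroes. It follows that every finite sum of non-negative powers of~$B$ is the
value of a word. This word is unique up to leading zeroes.

\subsection{Automata and monoids}\label{s.monoid}

A sequence~$x$ is \emph{$p/q$-automatic} if $x(n)=\tau(\psi\rep n)$, where
$\psi$ is a morphism from~$A^*$ onto a finite monoid~$M$ and
$\tau\colon M\to\C$. One may take for~$M$ the transition monoid of the automaton.

The minimal ideal of~$M$ contains an idempotent~$\iota$, and $G=\iota M\iota$ is
a group with identity~$\iota$ (see~\cite{CP}). We fix a word~$z$ with
$\psi(z)=\iota$ and write
\[
[w]=\iota\,\psi(w)\,\iota\in G,
\qquad\text{so that}\qquad [uzv]=[u][v].
\]
The letter~$\sigma$ denotes an irreducible unitary matrix representation of~$G$.
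We call this the \emph{finite case}.

To treat Theorem~\ref{t.digit} at the same time, we also allow the
\emph{scalar case}. There $M=G$ is the unit circle, $\psi(a)=e(f(a))$ for
$a\in A$, the word~$z$ is empty, and $\sigma$ is the identity.

\subsection{Gowers norms}

Let $\mathcal Z$ be a finite abelian group and $k\ge2$. For
$\omega\in\{0,1\}^k$, let $|\omega|=\sum\omega_i$, and let $\mathcal C$ denote
complex conjugation. The \emph{Gowers norm} of $g\colon\mathcal Z\to\C$ is
defined by
\[
\|g\|_{U^k}^{2^k}=\E_{y,h_1,\dots,h_k\in\mathcal Z}\prod_{\omega}
\mathcal C^{|\omega|}g(y+\omega_1h_1+\dots+\omega_kh_k).
\]
Given functions $F_\omega$ of $k$ variables, each variable ranging over a measure
space of mass at most~$1$, put
\[
\langle (F_\omega)\rangle=\int\prod_\omega
\mathcal C^{|\omega|}F_\omega(t_1^{\omega_1},\dots,t_k^{\omega_k})\,dt^0dt^1,
\qquad \|F\|_\square^{2^k}=\langle(F)\rangle .
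\]
We use two standard consequences of the Cauchy--Schwarz inequality
\cite[Appendix~B]{GT}. If $|b_i|\le1$ and $b_i$ does not depend on~$t_i$, then
\begin{equation}\label{q.cs}
\Bigl|\int F\prod_{i}b_i\Bigr|\le\|F\|_\square,
\qquad\text{and in general}\qquad
|\langle(F_\omega)\rangle|\le\prod_\omega\|F_\omega\|_\square .
\end{equation}
For uniform variables in~$\mathcal Z$, the function $g(t_1+\dots+t_k)$ has box
norm $\|g\|_{U^k}$.

\section{Blocks of digits: a combinatorial point of view}\label{s.comb}

The carry at~$n$ goes beyond the last $\rho$ digits exactly when
$P^\rho(n+1)\ne P^\rho(n)$. This happens with frequency~$B^{-\rho}$, and the sum
of these frequencies is the carry propagation $p/(p-q)$ of~\cite{BFRS}. We need
the same estimate for a carry that starts in the middle of the word.

\begin{definition}
Given $C_0$ and $\rho\le j$, an integer~$n$ is \emph{unstable at~$j$} if
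$P^\rho(y)\neq P^j(n)$ for some integer~$y$ with $|y-P^{j-\rho}(n)|\le C_0$.
\end{definition}

\begin{lemma}\label{l.carry}
If $B^j\le Y$, the number of $n\in[0,Y]$ that are unstable at~$j$ is
$O_{C_0}(YB^{-\rho})$.
\end{lemma}

\begin{proof}
The monotone map $P^\rho$ has $O_{C_0}(YB^{-j})$ jumps within distance~$C_0$ of
the interval $P^{j-\rho}([0,Y])$. If $n$ is unstable, then $P^{j-\rho}(n)$ is
within distance~$C_0$ of one of these jumps. Each value of $P^{j-\rho}$ is taken
$O(B^{j-\rho})$ times.
\end{proof}

Although the digits are not independent, any two short blocks nearly are.

\begin{lemma}\label{l.two}
Let $0\le j\le j'$. Suppose that the intervals $[j,j+\nu)$ and $[j',j'+\nu')$
have at most~$\rho$ positions in common, and that
$YB^{-j'}\ge p^{\kappa\nu+\nu'}$. Then the number of $n\in[0,Y]$ with prescribed
values of $W_{j,\nu}(n)$ and $W_{j',\nu'}(n)$ is $O(Yp^{\rho-\nu-\nu'})$.
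\end{lemma}

\begin{proof}
Suppose first that $j'-j\ge\kappa\nu$, that is, $B^{j'-j}\ge p^\nu$. We go down
the tree. There are $O(YB^{-j'}p^{-\nu'})$ choices for $P^{j'}(n)$. Then $P^j(n)$
lies in a given interval of length $O(B^{j'-j})$ and in a given class
modulo~$p^\nu$, which leaves $O(B^{j'-j}p^{-\nu})$ choices. Finally there are
$O(B^j)$ choices for~$n$.

Otherwise, both blocks are contained in $[j,j+t)$ for an integer
$t\le\kappa\nu+\nu'$. The conditions then restrict $P^j(n)$ to a proportion at
most $p^{\rho-\nu-\nu'}$ of the classes modulo~$p^t$. Since $YB^{-j}\ge p^t$, this
leaves $O(YB^{-j}p^{\rho-\nu-\nu'})$ choices for $P^j(n)$, and we conclude as
before.
\end{proof}

\section{Automata and cubes: an algebraic point of view}\label{s.alg}

\subsection{The group of cubes}

A \emph{$k$-cube of length~$L$} is a tuple $(y,h_1,\dots,h_k)$ of words of
length~$L$ such that, for every $\omega\in\{0,1\}^k$, the addition of~$y$ and of
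the~$h_i$ with $\omega_i=1$ ends with carry zero. Let $x_\omega$ be the word that
results. The \emph{label} of the cube is
$\gamma=(\sigma[x_\omega])_\omega\in\sigma(G)^{2^k}$.

A cube can be extended on either side. If we replace~$y$ by $0^tzy$ and pad
the~$h_i$ with zeroes on the left, each coordinate of the label is multiplied on
the left by $\sigma[0^t]$. If we replace~$y$ by $yzw$ and pad the~$h_i$ on the
right, each coordinate is multiplied on the right by~$\sigma[w]$.

Let $\Gamma_k$ be the group generated by the elements $\gamma^{-1}\gamma'$, where
$\gamma$ and~$\gamma'$ are the labels of two $k$-cubes of the same length. By
extension on the right, it is normalized by the diagonal copy of~$\sigma(G)$. Let
$\Pi(\gamma)=\bigotimes_\omega\mathcal C^{|\omega|}\gamma_\omega$.

\begin{definition}
The representation~$\sigma$ is \emph{uniform} if, for every $k\ge2$, no nonzero
vector is fixed by $\Pi(\Gamma_k)$.
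\end{definition}

\begin{proposition}\label{p.gowers}
Let $\sigma$ be uniform and $k\ge2$. There exists $c>0$ such that, uniformly in
$s,t\in M$ and $\lambda,\rho\ge0$, every entry~$g$ of the function
\[
x\longmapsto\sigma\bigl(\iota\,s\,\psi(a_{\rho+\lambda-1}(x)\cdots a_\rho(x))\,t\,\iota\bigr)
\]
on $\Z/p^{\lambda+\rho}\Z$ satisfies $\|g\|_{U^k}\ll p^{-c\lambda}$.
\end{proposition}

\begin{proof}
As the dimension is finite, finitely many generators $\gamma^{-1}\gamma'$ already
have no common nonzero fixed vector. Extension on the left does not change
$\gamma^{-1}\gamma'$. We can therefore find a finite set~$\mathcal S$ of cubes of
one common length such that no nonzero vector has the same image under all the
$\Pi(\gamma)$, $\gamma$ a label of a cube in~$\mathcal S$. By strict convexity,
the mean of these unitary operators has norm $1-\eta_1<1$.

Choose $y,h_1,\dots,h_k$ at random in $\Z/p^{\lambda+\rho}\Z$. Their digits are
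independent and uniform, and those of $y+\sum\omega_ih_i$ are given
by~\eqref{q.add}. Call a run of consecutive columns \emph{special} if it consists,
from right to left, of:
\begin{itemize}
\item $(k+1)p$ columns of zeroes;
\item the word~$z$ in~$y$, and zeroes in the~$h_i$;
\item a cube of~$\mathcal S$;
\item again the word~$z$ in~$y$, and zeroes in the~$h_i$.
\end{itemize}
Special runs have a fixed length~$\ell$. Among the $\lfloor\lambda/\ell\rfloor$
consecutive runs of that length which start at position~$\rho$, each is special
with a fixed probability $\eta_2>0$, independently of the others.

Condition on which runs are special and on all columns outside their cubes. The
cubes are then independent and uniform in~$\mathcal S$. The columns of zeroes
clear all carries, and no carry leaves a cube. So the choice of a cube affects
only the digits in its own columns, and in each of the $2^k$ sums these digits lie
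between two occurrences of~$z$. The tensor product of the $2^k$ matrices, suitably
conjugated, thus has the form
\[
U_0\,\Pi(\gamma_1)\,U_1\cdots\Pi(\gamma_r)\,U_r ,
\]
where the~$\gamma_i$ are the labels of the cubes and the unitary matrices~$U_i$ do
not depend on them. Its conditional mean has norm at most $(1-\eta_1)^r$. Its mean
therefore has norm at most $(1-\eta_1\eta_2)^{\lfloor\lambda/\ell\rfloor}$, and
$\|g\|_{U^k}^{2^k}$ is one of the entries of that mean.
\end{proof}

\subsection{Representations that are not uniform}

\begin{proposition}\label{p.periodic}
In the finite case, suppose that $\sigma$ is not uniform. There exist
$Q_0,T\ge1$ such that, for all sufficiently long words~$w$, the matrix
$\sigma[w]$ depends only on $\val(w)\bmod Q_0$ and on $|w|\bmod T$.
\end{proposition}

\begin{proof}
Fix~$k$ such that $\Pi(\Gamma_k)$ fixes a nonzero vector, and fix a
vertex~$\omega$. Consider the elements of~$\Gamma_k$ that are trivial outside the
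coordinate~$\omega$. Their $\omega$-coordinates form a normal subgroup
of~$\sigma(G)$ which has a nonzero fixed vector. Since $\sigma$ is irreducible,
this subgroup is trivial. Hence:
\begin{equation}\label{q.corner}
\begin{minipage}{.8\textwidth}
if the labels of two $k$-cubes of the same length agree at all vertices but one,
then they are equal.
\end{minipage}
\end{equation}

Let $v$ be the value of a word. For $L$ large, write $\sigma_L(v)=\sigma[w]$,
where $w$ is the word of length~$L$ and value~$v$. Put $Q_0=(|G|^k)!$, fix
$j\ge0$, and consider the tuples
\[
\chi_t=\bigl(\sigma_L(v+(t+i)B^j)\bigr)_{0\le i<k},
\qquad 0\le t\le Q_0 ,
\]
with $L$ large enough for all the values involved. Apply~\eqref{q.corner} to the
cubes with $\val(y)=v+tB^j$ and $\val(h_i)=B^j$, at the vertices $1\cdots1$ and
$0\cdots0$. We find that $\chi_t=\chi_{t'}$ if and only if
$\chi_{t+1}=\chi_{t'+1}$. So $(\chi_t)$ is periodic with period at most~$|G|^k$,
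and
\begin{equation}\label{q.period}
\sigma_L(v+Q_0B^j)=\sigma_L(v)\qquad\text{for all large }L .
\end{equation}

Now let $w,w'$ have the same length and congruent values modulo~$Q_0$. The
difference between $\val(zw)$ and $\val(zw')$ is $Q_0$ times an integer
combination of powers of~$B$. By adding terms $Q_0B^j$ to each of them, we can
make them equal. By~\eqref{q.period}, $\sigma[0^tzw]=\sigma[0^tzw']$ for
large~$t$, and therefore $\sigma[w]=\sigma[w']$.

Finally, choose a word~$w_0$ in each class of values modulo~$Q_0$. If $w$ is long
and in the class of~$w_0$, then $\sigma[w]=\sigma[0^{|w|-|w_0|}w_0]$. This is
eventually periodic in~$|w|$ because $M$ is finite.
\end{proof}

\begin{proposition}\label{p.scalar}
In the scalar case, if $\sigma$ is not uniform, then $f(a)=\beta a$ for
some~$\beta$ with $(p-q)\beta\in\Z$.
\end{proposition}

\begin{proof}
Extend~$f$ additively to words. For some~$k$, the sum
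$\sum_\omega(-1)^{|\omega|}f(x_\omega)$ is the same for all $k$-cubes of a given
length. Taking all $h_i$ equal to zero shows that it vanishes.

The fibers of~$P^\ell$ have mean size~$B^\ell$. So there are $\ell$ and $n\ge0$
such that $P^\ell$ is constant on $\{n,\dots,n+k-1\}$ and
$P^\ell(n+k)=P^\ell(n)+1$. Let $v_i$ be the word formed by the last $\ell$ digits
of~$n+i$. For a word~$w$, let $w^+$ be the word of value $\val(w)+q$; we pad both
with enough leading zeroes. Take $y=wv_0$ and $\val(h_i)=q$. By~\eqref{q.split},
$x_\omega=wv_{|\omega|}$ for $|\omega|<k$, while the last vertex is~$w^+v_k$. The
vanishing of the alternating sum shows that $f(w^+)-f(w)$ is a constant~$c$. With
$w=0$ we get $c=f(q)$.

If $w$ is a single digit~$a$, this reads
\[
f(a+q)-f(a)=c\quad(a<p-q),
\qquad
f(a+q-p)-f(a)=0\quad(a\ge p-q).
\]
Summing over~$a$ gives $(p-q)c=0$ in $\R/\Z$. Since $\gcd(q,p-q)=1$, there is
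$\beta\in(p-q)^{-1}\Z$ with $q\beta=c$ in~$\R/\Z$. The function $f(a)-\beta a$ is
then invariant under the cyclic permutation $a\mapsto a+q\bmod p$, and it vanishes
at~$0$.
\end{proof}

\section{Sums over primes: an analytic point of view}\label{s.ana}

\subsection{An inequality with labels}

In~\eqref{q.cs}, the factor~$b_i$ may not depend on~$t_i$. We shall allow it to
depend on a \emph{label} of~$t_i$, provided that the label says little about the
contribution of~$t_i$ to the argument of~$g$.

\begin{lemma}\label{l.box}
Let $t_1,\dots,t_k$, $k\ge2$, be independent random variables with finite ranges.
Let $h_i\in\mathcal Z$ and $z_i$ be functions of~$t_i$, where $z_i$ takes at
most~$L_i$ values. Let $c_i$ be the probability that two independent copies
of~$t_i$ give the same pair $(z_i,h_i)$. Let $b_i$ be a function of~$z_i$ and of
the~$t_j$, $j\ne i$. If $|b_i|\le1$ and $|g|\le1$, then for every $K\ge1$,
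\[
\Bigl|\E\,g(h_1+\dots+h_k)\prod_ib_i\Bigr|
\le K^2\,\|g\|_{U^k}^{1/2}+\frac1K\sum_i\bigl(1+c_iL_i|\mathcal Z|\bigr).
\]
\end{lemma}

\begin{proof}
Call a value $(z,h)$ of $(z_i,h_i)$ \emph{good} if
\[
\Prob(z_i=z)\ge\frac1{KL_i}
\qquad\text{and}\qquad
\Prob(z_i=z,\,h_i=h)\le\frac{K}{L_i|\mathcal Z|}.
\]
The first condition fails with probability at most~$1/K$. By Markov's inequality,
the second fails with probability at most $c_iL_i|\mathcal Z|/K$. Discarding the
values that are not good accounts for the last term.

Now condition on all the labels. The remaining part of the law of~$h_i$ has a
density $u_i\le K^2$ with respect to the uniform measure, and $b_i$ no longer
depends on~$t_i$. By the first inequality in~\eqref{q.cs}, the $2^k$-th power of
the modulus of the conditional mean is at most
\[
\E_{h^0,h^1\in\mathcal Z^k}\prod_iu_i(h_i^0)\,u_i(h_i^1)
\prod_\omega\mathcal C^{|\omega|}g(h_1^{\omega_1}+\dots+h_k^{\omega_k}).
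\]
Attach the weights to the vertices $0\cdots0$ and $1\cdots1$. The second
inequality in~\eqref{q.cs} bounds this expression by
$K^{4k}\|g\|_{U^k}^{2^k-2}$. It remains to note that $4k\le2^{k+1}$ and
$2^k-2\ge2^{k-1}$.
\end{proof}

\subsection{Linear and bilinear sums}

In the rest of this section, $\sigma$ is uniform and $\ell_0\ge0$ is fixed. We
consider the functions
\begin{equation}\label{q.F}
F(n)=\one_I(n)\;\one_{n\equiv n_0\ (\mathrm{mod}\ p^{\ell_0})}\;e(\theta n)\;
\sigma\bigl(\iota\,s\,\psi(a_{J-1}(n)\cdots a_{\ell_0}(n))\,t\,\iota\bigr)_{i_1i_2},
\end{equation}
where $I\subseteq[1,X]$ is an interval and $B^J\ge X^{2/3}$. All estimates are
uniform in $I,J,n_0,\theta,s,t$ and in the indices $i_1,i_2$.

\begin{proposition}\label{p.bilinear}
\textup{(i)} There exists $\delta_0>0$ such that $\sum_nF(n)\ll X^{1-\delta_0}$.

\textup{(ii)} For every $0<\varepsilon\le1/2$, there exists $\delta>0$ with the
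following property. If $X^\varepsilon\le D\le N$, $DN\le X$ and
$|\alpha|,|\beta|\le1$, then
\[
\sum_{D<d\le2D}\ \sum_{N<n\le2N}\alpha(d)\,\beta(n)\,F(dn)\ll DNX^{-\delta}.
\]
\end{proposition}

\begin{proof}
We begin with~(ii), and assume that $X$ is large.

\medskip\noindent\emph{Step 1: the blocks.}
Let $C=\lceil\kappa\rceil+6$ and $H=\lfloor X^\eta\rfloor$. Let $j_-$ be the least
integer with $B^{j_-}\ge H^{C+3}$. We fix $\eta>0$, in terms of $\varepsilon,p,q$
only, so small that
\begin{equation}\label{q.small}
p^{\kappa j_-}H^{C+5}\le X^{\varepsilon/10}.
\end{equation}
Let $\lambda=\lfloor\log H/(2\log p)\rfloor$. An integer $\rho\le\lambda$ will be
chosen in Step~5. With $\nu=\lambda+\rho$, we have $p^\nu\le H$.

Starting from~$j_-$, cut the positions into consecutive blocks of
length~$\lambda$. Stop at the first cut~$j_+$ such that $B^{j_+}\ge DH^4$. Then
\[
B^{j_+}\le DH^5\le\min(X^{2/3},DN),
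\]
and the number~$m$ of blocks is bounded in terms of~$\eta$. The \emph{main} block
is the first one whose starting position~$j_*$ satisfies
$B^{j_*}\ge X^{\varepsilon/2}$. Thus $B^{j_*}\le X^{\varepsilon/2}H$. We write
$\mathcal J$ for the set of starting positions of the $m-1$ other blocks.

In the finite case, we sum over the possible images under~$\psi$ of the parts of
the word that lie below~$j_-$, above~$j_+$, and in each block of~$\mathcal J$.
This writes~$F$ as a sum of at most $|M|^{m+1}$ functions of the form
\begin{equation}\label{q.product}
\one_I(n)\,e(\theta n)\,b_-(n\bmod p^{j_-})\,b_+(P^{j_+}(n))\,
g\bigl(W_{j_*-\rho,\nu}(n)\bigr)\prod_{j\in\mathcal J}b_j\bigl(W_{j,\lambda}(n)\bigr).
\end{equation}
All factors are bounded by~$1$, and $g$ is one of the functions of
Proposition~\ref{p.gowers}; in particular $g(y)$ depends only on
$P^\rho(y)\bmod p^\lambda$. In the scalar case, $F$ itself has this form. We may
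therefore assume that $F$ is given by~\eqref{q.product}.

\medskip\noindent\emph{Step 2: the shifts.}
We introduce $k=m+2$ independent random integers. Each is uniform in its range,
and has a label~$z$ and a contribution~$h$ in $\mathcal Z=\Z/p^\nu\Z$:
\[
\begin{array}{l|l|l|l}
\text{variable}&\text{range}&\text{label }z&\text{contribution }h\\ \hline
u&[0,H^2)&\text{none}&W_{j_*-\rho,\nu}(nu)\\
r_-&[0,p^{j_-}H^2)&r_-\bmod p^{j_-}&W_{j_*-\rho,\nu}(dr_-)\\
r_j\ (j\in\mathcal J)&[0,H^C)&W_{j-\rho,\nu}(dr_j)&W_{j_*-\rho,\nu}(dr_j)\\
r_+&[0,H^2)&\text{none}&W_{j_*-\rho,\nu}(dr_+)
\end{array}
\]
Let $r=r_-+r_++\sum_jr_j$ and $S=(d+u)(n+r)$. Extend $\alpha$ and~$\beta$ by zero.
The sum to be estimated equals
\begin{equation}\label{q.shifted}
\sum_{D/2<d\le2D}\ \sum_{N/2<n\le2N}\E\ \alpha(d+u)\,\beta(n+r)\,F(S).
\end{equation}
Our choices, together with $B^\rho\le H$, ensure that
\begin{equation}\label{q.cross}
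ur_j\le B^{j-\rho}\quad(j\in\mathcal J),
\qquad ur\ll B^{j_*-\rho},
\qquad (d+u)r_+\ll B^{j_+-\rho}.
\end{equation}

\medskip\noindent\emph{Step 3: the carries.}
By~\eqref{q.linear} and~\eqref{q.cross}, each of the integers
\begin{align*}
y_j&=P^{j-\rho}\bigl(S-(d+u)r_j\bigr)+P^{j-\rho}(dr_j)\qquad(j\in\mathcal J),\\
y_{j_+}&=P^{j_+-\rho}\bigl(S-(d+u)r_+\bigr),\\
y_{j_*}&=P^{j_*-\rho}(dn)+P^{j_*-\rho}(nu)+\sum_{i\in\mathcal J\cup\{-,+\}}P^{j_*-\rho}(dr_i)
\end{align*}
is within a constant~$C_0$ of the corresponding $P^{j-\rho}(S)$. Unless $S$ is
unstable at one of these $m+1$ positions, we may replace $P^j(S)$ by $P^\rho(y_j)$
in each factor of~\eqref{q.product}. We may also replace $\one_I(S)$ by
$\one_I(S-(d+u)r_+)$, unless $S$ is within $O(DH^2)$ of an end of~$I$.

For given shifts, each integer $S\le9DN$ comes from at most $X^{o(1)}$ pairs
$(d,n)$, by the divisor bound. By Lemma~\ref{l.carry}, the replacements
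change~\eqref{q.shifted} by
\begin{equation}\label{q.error}
O\bigl(DNX^{o(1)}(B^{-\rho}+H^2/N)\bigr).
\end{equation}

Now fix $d$ and~$n$. After the replacements, the factors have the following
properties.
\begin{itemize}
\item The main factor is $g(y+\sum h)$, where $y=W_{j_*-\rho,\nu}(dn)$ is constant
and the sum runs over the $k$ contributions.
\item The factor~$b_j$ depends on~$r_j$ only through its label, since
$P^\rho(y_j)\bmod p^\lambda$ is determined by $y_j\bmod p^\nu$.
\item The factor~$b_-$ depends on~$r_-$ only through its label.
\item The factors $b_+$, $\one_I$ and $\alpha(d+u)$ do not depend on~$r_+$, and
$\beta(n+r)$ does not depend on~$u$.
\item The phase $e(\theta S)$ is a product of factors, each of which involves at
most two of the $k\ge3$ variables.
\end{itemize}
The mean in~\eqref{q.shifted} thus has the form required by Lemma~\ref{l.box}.

\medskip\noindent\emph{Step 4: the collisions.}
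We claim that for each of the $k$ variables, on average over $(d,n)$,
\begin{equation}\label{q.collision}
c_iL_i|\mathcal Z|\ll X^{o(1)}p^\rho ,
\end{equation}
where $L_i$ is $p^\nu$ for~$r_j$, is $p^{j_-}$ for~$r_-$, and is~$1$ for $u$
and~$r_+$.

Consider~$r_j$, whose range has size $R=H^C$, and let $r_j'$ be an independent
copy. The event $r_j=r_j'$ has probability $1/R\le p^{-2\nu}$. If $r_j\ne r_j'$
and they give the same label and the same contribution, put
$v=d\,|r_j-r_j'|\le2DR$. By~\eqref{q.linear}, both $W_{j-\rho,\nu}(v)$ and
$W_{j_*-\rho,\nu}(v)$ lie in a fixed set of $O(1)$ residues. These two blocks have
at most~$\rho$ positions in common, and
\[
DR\,B^{-j_+}\ge H^{C-5}\ge p^{(\kappa+1)\nu}.
\]
By Lemma~\ref{l.two}, there are $O(DR\,p^{\rho-2\nu})$ possible values of~$v$. When
$d$ is also chosen at random, each of them has probability $O(X^{o(1)}/(DR))$, by
the divisor bound. This proves~\eqref{q.collision} for~$r_j$.

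For~$r_-$, equality has probability at most $p^{-j_--\nu}$. In a collision without
equality, $v$ is divisible by~$p^{j_-}$, and we apply Lemma~\ref{l.two} to the
blocks $[0,j_-)$ and $[j_*-\rho,j_*+\lambda)$. Its hypothesis holds because
$DB^{-j_*}\ge X^{\varepsilon/2}/H\ge p^{\kappa j_-+\nu}$ by~\eqref{q.small}. For
$r_+$ and~$u$ there is only the main block, so the first block of
Lemma~\ref{l.two} is empty. In the case of~$u$, the average is taken over~$n$
instead of~$d$.

\medskip\noindent\emph{Step 5: conclusion.}
As $k$ is bounded, Proposition~\ref{p.gowers} gives $\|g\|_{U^k}\ll p^{-c\lambda}$,
with a constant $0<c\le1$ that does not depend on~$\rho$. Apply Lemma~\ref{l.box}
with $K=p^{2\rho}$ and sum over $d$ and~$n$. By~\eqref{q.error}
and~\eqref{q.collision}, the sum~\eqref{q.shifted} is
\[
\ll DN\Bigl(p^{4\rho-c\lambda/2}+X^{o(1)}\bigl(p^{-\rho}+B^{-\rho}+H^2/N\bigr)\Bigr).
\]
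The choice $\rho=\lfloor c\lambda/16\rfloor$ proves~(ii), since
$\lambda\gg\log X$.

\medskip
For~(i), take the blocks of Step~1 with $\varepsilon=1/2$ and
$D=\lceil X^{1/2}\rceil$. Set $d=1$, omit the variable~$u$, and multiply the sizes
of the ranges of $r_-$, $r_j$ and~$r_+$ by~$D$. Then $S=n+r$ and
\[
\sum_nF(n)=\sum_{1\le n\le X}\E\,F(n+r)+O(X^{2/3}).
\]
The integers $dr_i$ and~$v$ have the same sizes as before. Steps~3 to~5 therefore
apply with $k=m+1$ and with $X$ in place of~$DN$, and the divisor bound is no
longer needed.
\end{proof}

\subsection{Sums over primes}

\begin{proposition}\label{p.primes}
There exists $\delta>0$ such that $\sum_n\Lambda(n)F(n)\ll X^{1-\delta}$ for all
the functions~\eqref{q.F}.
\end{proposition}

\begin{proof}
We use Vaughan's identity \cite[\S13.4]{IK} with both parameters equal to
$V=X^{\delta_0/4}$. After partial summation, a dyadic decomposition and the
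divisor bound, it gives
\[
\sum_n\Lambda(n)F(n)\ll X^{o(1)}\Bigl(V+
\sum_{d\le V^2}\max_{I'}\Bigl|\sum_{n\in I',\ d\mid n}F(n)\Bigr|+\Sigma\Bigr).
\]
Here $I'$ runs through the intervals, and $\Sigma$ is the largest modulus of a
bilinear sum as in Proposition~\ref{p.bilinear}(ii) with $D,N\ge V/2$ and
$DN\le X$.

The condition $d\mid n$ is an average of additive characters, which only
modify~$\theta$. By Proposition~\ref{p.bilinear}(i), the middle term is
$O(V^2X^{1-\delta_0})=O(X^{1-\delta_0/2})$. In~$\Sigma$ we may assume $D\le N$ by
symmetry, and Proposition~\ref{p.bilinear}(ii) applies with
$\varepsilon=\delta_0/5$.
\end{proof}

\section{The digits of primes}\label{s.end}

\subsection{The sum of digits}

\begin{proof}[Proof of Theorem~\ref{t.digit}]
We are in the scalar case, and $\sigma$ is uniform by Proposition~\ref{p.scalar}.
On $[1,X]$, the function $e(s_f(n)+\theta n)$ has the form~\eqref{q.F}, with
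$\ell_0=0$ and $J$ large. Apply Propositions~\ref{p.bilinear}(i)
and~\ref{p.primes}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.gelfond}]
Detect the congruence $s(\varpi)\equiv b\bmod m$ with the characters
$e(t(s(\varpi)-b)/m)$, $0\le t<m$. There are $d$ values of~$t$ for which $m$
divides $t(p-q)$. Together they detect the congruence modulo~$d$, and they give
the main term, since $s(n)\equiv\val\rep n=qn\pmod{p-q}$. For the other values,
use Theorem~\ref{t.digit} with $f(a)=ta/m$, and partial summation. The last
assertion follows in the same way from Weyl's criterion.
\end{proof}

\subsection{Automatic sequences}

\begin{proof}[Proof of Theorem~\ref{t.auto}]
We keep the notation of Section~\ref{s.monoid}. Choose $Q_0$ and~$T$ so that
Proposition~\ref{p.periodic} holds for all the non-uniform irreducible
representations of~$G$, and put $Q=pQ_0$. Let $\Lambda_Q(n)$ be $Q/\varphi(Q)$ if
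$\gcd(n,Q)=1$, and $0$ otherwise. Let $\Omega$ be one of the three weights $1$,
$\Lambda$, $\Lambda_Q$.

Fix two large integers $r$ and~$\ell_0$, and let $J=\lfloor\log_BX\rfloor-r$. We
classify the integers $1\le n\le X$ according to their ancestor
$m=P^J(n)\le B^{r+1}$ and to the word~$v$ formed by their last $\ell_0$ digits. The
number of classes is bounded as $X\to\infty$. The fiber $I_{m,J}$ of~$P^J$
above~$m$ is an interval. Its least element~$n_J$ satisfies
$n_{J+1}=\lceil Bn_J\rceil$, so that $n_J=\omega_mB^J+O(1)$ for some real
number~$\omega_m$.

By the prime number theorem in arithmetic progressions, the sum of~$\Omega$ over
the integers of an interval $I\subseteq[1,X]$ that lie in a given class modulo
$p^{\ell_0}Q$ is $|I|$ times a density, up to $o(X)$. These densities are the same
for $\Lambda$ and for~$\Lambda_Q$.

\medskip\noindent\emph{Negligible classes.}
The proportion of words of length~$i$ that avoid the factor~$z$ tends to zero as
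$i\to\infty$, and the last $i$ digits of the integers are equidistributed. Hence
$\rep m$ avoids~$z$ for only $o(B^r)$ values of~$m$, and $v$ avoids~$z$ for only
$o(p^{\ell_0})$ words~$v$. Recall that $|I_{m,J}|\ll B^{-r}X$. The classes in which
$m=0$, or $\rep m$ avoids~$z$, or $v$ avoids~$z$, thus have total weight at most
$(\varepsilon+o(1))X$, where $\varepsilon\to0$ as $r,\ell_0\to\infty$.

\medskip\noindent\emph{The other classes.}
Write $\rep m=u_1zu$ and $v=u'zu_2$. Then $\rep n=u_1z\,uwu'\,zu_2$, where
$w=a_{J-1}(n)\cdots a_{\ell_0}(n)$, and
\[
x(n)=\tau\bigl(\psi(u_1)\,[uwu']\,\psi(u_2)\bigr).
\]
Every function on~$G$ is a linear combination of entries of irreducible
representations. It is therefore enough to sum $\Omega(n)\,\sigma[uwu']$ over the
class.

If $\sigma$ is uniform, the entries of $\sigma[uwu']$ on the class have the
form~\eqref{q.F}. The sum is then $o(X)$. For $\Omega=\Lambda$ this is
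Proposition~\ref{p.primes}. For the two periodic weights it follows from
Proposition~\ref{p.bilinear}(i), on expanding them in additive characters.

If $\sigma$ is not uniform, we use the identity
\[
qn=\val(u_1z)\,B^{J+|u|}+\val(uwu')\,B^{|zu_2|}+\val(zu_2).
\]
Since $|zu_2|\le\ell_0$, it shows that $\val(uwu')\bmod Q_0$ is determined by the
residues of~$n$ and of~$B^J$ modulo $p^{\ell_0}Q$. The latter residue is eventually
periodic in~$J$. By Proposition~\ref{p.periodic}, for large~$J$ the matrix
$\sigma[uwu']$ depends only on $n\bmod p^{\ell_0}Q$ and on $J\bmod T'$, for a
suitable multiple~$T'$ of~$T$.

\medskip\noindent\emph{Conclusion.}
Adding up all the classes, we obtain
\begin{equation}\label{q.final}
\frac1X\sum_{n\le X}\Omega(n)\,x(n)=
\sum_{m\le B^{r+1}}c_\Omega(m,J\bmod T')\,
\frac{|I_{m,J}\cap[1,X]|}{X}+O(\varepsilon)+o(1),
\end{equation}
with coefficients that satisfy $c_\Lambda=c_{\Lambda_Q}$. As $Q$ does not depend
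on~$\varepsilon$, the first assertion follows.

The ends of $I_{m,J}$ are $\omega_mB^J+O(1)$ and $\omega_{m+1}B^J+O(1)$. So, up to
$o(1)$, the sum on the right of~\eqref{q.final} is a bounded, piecewise continuous,
periodic function of~$\log X$. Such a function has a mean value with respect to
$dX/X$. Letting $\varepsilon$ tend to zero, we see that the left side
of~\eqref{q.final} has one as well. By partial summation, this is the second
assertion.
\end{proof}

\begin{remark}
The exponents that come out of the proof are very small, because the Gowers norms
involved have a high order. The argument does not cover Gelfond's third question,
on the values of polynomials. Being an average over many integers, it also gives no
information on a single branch of the tree of representations, which is what
Mahler's problem would require.
\end{remark}

\end{document}
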